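\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\inner}[1]{\langle#1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lessapprox}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title{Small Data Scattering for the Zakharov System in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove scattering for the Zakharov system on $\R^2$ when the Schr\"odinger datum is small. The data need an arbitrarily small spatial weight and slightly more than half an angular derivative, and the wave datum may be large. The proof combines local smoothing along the sound cone with an endpoint trilinear estimate of Christ--Kiselev type. We also show that small data scattering fails in the energy space.
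\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{History and Motivation}
The Zakharov system \cite{Zak72}
\begin{equation}\label{eq Z}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2
\end{equation}
couples the envelope $u:\R^{1+d}\to\mathbb{C}$ of a Langmuir wave to the fluctuation $n:\R^{1+d}\to\R$ of the ion density. Its energy space is $(u,n,\partial_tn)\in H^1\times L^2\times\dot H^{-1}$. Local well-posedness was established in \cite{BC96,GTV97}. For $d=2$, Bejenaru, Herr, Holmer, and Tataru \cite{BHHT09} reached $L^2\times H^{-1/2}\times H^{-3/2}$, and finite energy solutions of small mass are global \cite{AA84,GM94,BC96}.

Whether a small solution scatters, that is, approaches a solution of the linear system, depends strongly on the dim\-en\-sion. For $d=4$ it does so in the energy space \cite{BGHN15}, and Candy and Nakanishi \cite{CN26} recently extended this to all solutions below the ground state. For $d=3$, wave operators were constructed in \cite{OT93,Shi04,GV06}. Small data scattering for $d=3$ was proved by Guo and Nakanishi \cite{GN14} for radial data, by Hani, Pusateri, and Shatah \cite{HPS13} for weighted data, and in \cite{GLNW14,Guo16} for data with angular regularity.

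Much less is known in the plane. Ginibre and Velo \cite{GV06} solved the final state problem when the asymptotic wave vanishes. For the initial value problem, Candy and Nakanishi \cite[Section 1]{CN26} record that small data scattering for $d\leq2$ is open in every function space.

The difficulty is already visible for free solutions. In the plane $n$ decays only like $t^{-1/2}$, and $\norm{nu}_{L^2}$ is typically of size $t^{-1}$, which is not integrable. The main contribution comes from the part of $u$ that moves at the speed of sound and so stays beside the wave front $|x|=t$.

\subsection{Goal and Scope of the Current Work}
We settle this problem for $d=2$. Put $B=|\nabla|^{-1/2}n+i|\nabla|^{-3/2}\partial_tn$, so that \eqref{eq Z} becomes
\begin{equation}\label{eq ZB}
i\partial_tu+\Delta u=u\,|\nabla|^{1/2}\operatorname{Re}B,\qquad i\partial_tB-|\nabla|B=|\nabla|^{1/2}|u|^2 .
\end{equation}

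Our use of local smoothing is suggested by the work of Wilson and Yu \cite{WY26} on bilinear estimates for $-\Delta+V$. They expand around the free flow with Duhamel's formula and absorb a potential of any size by local smoothing. They then pass from free to retarded estimates at the endpoint excluded by the Christ--Kiselev lemma \cite{CK01}, paying an arbitrarily small power. We treat $n$ as a moving potential and work in Bourgain spaces, on each time interval $t\sim T$. We also lose a small power of $T$, and our task is to beat it.

Four estimates for free waves do this. The first holds for all angular modes, with a logarithmic loss. It is a polar coordinate relative of the convolution estimates in \cite{BHHT09}, and the use of angular regularity follows \cite{GLNW14}. The second gains a power of $T$ when one Schr\"odinger wave starts near the origin. The last two come from local smoothing along the sound cone, and apply when the acoustic wave starts near the origin. In the remaining configurations the gain comes from the spatial weights. The theorems of \cite{WY26} concern static potentials and $d\geq3$, so we prove the estimates that we need.

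\subsection{Main results}
Let $\Omega=x_1\partial_2-x_2\partial_1$. The operator $\inner{\Omega}^\mu$ multiplies the $k$th angular mode $f(|x|)e^{ik\theta}$ by $\inner{k}^\mu$. Define
\[
\norm{f}_{\HH^{s,\alpha,\mu}}=\norm{\inner{x}^\alpha\inner{\nabla}^s\inner{\Omega}^\mu f}_{L^2(\R^2)} .
\]

\noindent\underline{Scattering}

\begin{theorem}\label{thm main}
Let $d=2$, $s>0$, $\alpha>0$, and $\mu>\frac12$. There is $c>0$, and for every $M>0$ there is $\delta>0$, with the following property. If
\[
\norm{u_0}_{\HH^{s,\alpha,\mu}}\leq\delta,\qquad\norm{B_0}_{\HH^{s,\alpha,\mu}}\leq M,
\]
then \eqref{eq ZB} has a global solution $(u,B)\in C(\R;H^s\times H^s)$ with these data, and there are $u_\pm,B_\pm\in H^s$ such that
\[
\norm{u(t)-e^{it\Delta}u_\pm}_{H^s}+\big\|B(t)-e^{-it|\nabla|}B_\pm\big\|_{H^s}\lesssim_M\inner{t}^{-c},\qquad\pm t\geq0 .
\]
\end{theorem}

The solution is unique in the class described in Section~\ref{sec Scat}. For $s\geq1$ it is the usual energy solution, by the unconditional uniqueness theorem of \cite{MN09}.

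\begin{corollary}
Let $n_0,n_1$ be Schwartz functions on $\R^2$ with $\int n_1=0$, and let $u_0$ be a sufficiently small Schwartz function. Then the solution of \eqref{eq Z} with data $(u_0,n_0,n_1)$ scatters in the energy space.
\end{corollary}

Indeed, the leading singularity of $\widehat{B_0}$ at the origin is homogeneous of degree $-\frac12$ and smooth in the angle, so $B_0\in\HH^{1,1/4,1}$. The condition $\int n_1=0$ says exactly that the energy is finite.

\medskip
\noindent\underline{Failure of scattering}

Smallness in Sobolev spaces alone does not suffice.

\begin{theorem}\label{thm fail}
Let $d=2$, $s\geq1$, and $\alpha,\mu\geq0$ with $\alpha+\mu<\frac16$. There are Schwartz data $(u_0,B_0)$, arbitrarily small in $\HH^{s,\alpha,\mu}\times\HH^{s,\alpha,\mu}$, whose solution satisfies $\inf_t\norm{u(t)}_{L^4}>0$. For these data $u$ does not scatter, even in $L^2$.
\end{theorem}

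We do not determine the threshold between the two theorems, and we do not treat $d=1$.

\subsection{Organization of the Rest of This Paper}
Section~\ref{sec Prem} sets up the function spaces and the basic trilinear form. Section~\ref{sec Smooth} contains the smoothing estimates, and Section~\ref{sec CK} the endpoint lemma. Section~\ref{sec Free} gives the other estimates for free waves, and Section~\ref{sec Weight} combines all of these with the weights. Theorems~\ref{thm main} and \ref{thm fail} are proved in Sections~\ref{sec Scat} and \ref{sec Fail}.

\subsection{AI Statement}
This paper, including its proofs, was written by an AI system.

\section{Preliminaries}\label{sec Prem}

\subsection{Notations}
Until Section~\ref{sec Fail} we fix $s,\alpha,\mu$ as in Theorem~\ref{thm main}. We may assume $\alpha<\frac12$. Set
\[
\sigma=10^{-5}\min(s,\alpha),\qquad s'=\min(s,\tfrac12),\qquad b=\tfrac12+\eps,\qquad b_0=\tfrac12-2\eps,
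\]
where $\eps>0$ is sufficiently small in terms of $\sigma$. Implicit constants may depend on these numbers.

Let $P_N$, $N=1,2,4,\dots$, be radial inhomogeneous Littlewood--Paley projections, and let $\dot P_\lambda$, $\lambda\in2^{\mathbb Z}$, be homogeneous ones. We use $P_N$ for $u$ and $\dot P_\lambda$ for $B$. With $P_N$ we associate the base radius $R_*=1$, and with $\dot P_\lambda$ the base radius $R_*=\max(1,\lambda^{-1})$. For dyadic $R\geq R_*$, let $1_R$ be the indicator of $\{|x|<R\}$ if $R=R_*$, and of $\{R/2\leq|x|<R\}$ otherwise.

Let $I_1=[0,2]$ and $I_T=[T,2T]$ for $T=2,4,\dots$. Fix real cutoffs $\chi_T$ equal to $1$ on $I_T$, with $\chi_1\in C_c^\infty((-1,4))$ and $\chi_T(t)=\chi(t/T)$, $\chi\in C_c^\infty((\frac12,4))$, for $T\geq2$. For $h:\R\to L^2(\R^2)$ write
\[
\norm{h}_{b,T}=\norm{h(T\,\cdot)}_{H^b(\R;L^2)} .
\]

\subsection{Function Spaces}
We estimate the profiles $F=e^{-it\Delta}u$ and $G=e^{it|\nabla|}B$. Put $\lambda_-=\min(\lambda,1)$ and
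\[
m(N,R)=N^sR^\sigma,\qquad m'(\lambda,R)=\inner{\lambda}^s(\lambda_-R)^\sigma R^{\sigma/8} .
\]
Note that $\lambda_-R\geq1$ in the second weight. Define
\[
\norm{F}_X=\sup_{N,R}m(N,R)\norm{\inner{\Omega}^\mu1_RP_NF}_{L^2},\qquad
\norm{G}_Y=\sup_{\lambda,R}m'(\lambda,R)\big\|\inner{\Omega}^\mu1_R\dot P_\lambda G\big\|_{L^2}.
\]
For functions of time, $X_T$ and $Y_T$ are defined by replacing $L^2$ with $\norm{\cdot}_{b,T}$. A superscript $1$ means that the supremum is replaced by a sum. Clearly $X^1,Y^1\subset H^s$. Also
\begin{equation}\label{eq embed}
\norm{f}_X+\norm{f}_Y\lesssim\norm{f}_{\HH^{s,\alpha,\mu}} .
\end{equation}
For the pieces with $R=\lambda^{-1}>1$, this is Hardy's inequality $\||\xi|^{-\alpha}\hat g\|_{L^2}\lesssim\norm{|x|^\alpha g}_{L^2}$. For the others, it follows from the uniform boundedness of smooth dyadic multipliers on $L^2$ with the $A_2$ weight $\inner{x}^{2\alpha}$.

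\subsection{The Trilinear Form}
A \emph{configuration} is a choice of $T$, $(\lambda,R_1)$, $(N_2,R_2)$, and $(N_3,R_3)$. Given a configuration and $h_1,h_2,h_3\in L^2$, set
\begin{equation}\label{eq atoms}
G=\dot P_\lambda(1_{R_1}h_1),\qquad F_j=P_{N_j}(1_{R_j}h_j),\qquad V(t)=|\nabla|^{1/2}e^{\pm it|\nabla|}G,\qquad u_j(t)=e^{it\Delta}F_j .
\end{equation}
Each projection in \eqref{eq atoms} may be replaced by a fattened version. Define
\[
\Lambda_t(h_1,h_2,h_3)=\int_{\R^2}V(t)\,u_2(t)\,\overline{u_3(t)}\,dx .
\]
Let $K_0$ and $K$ be the best constants in
\begin{align*}
\Big|\int\chi_T(t)e^{i\tau t}\Lambda_t(h_1,h_2,h_3)\,dt\Big|&\leq K_0\prod_j\norm{h_j}_{L^2}\qquad(\tau\in\R),\\
\Big|\int\chi_T(t)\Lambda_t(h_1(t),h_2(t),h_3(t))\,dt\Big|&\leq K\prod_j\norm{h_j}_{b_0,T} .
\end{align*}
Here either sign is allowed, and \emph{each $h_j$ lies in a single, arbitrary, angular mode}. The functions in \eqref{eq atoms} and their Fourier transforms then have radial moduli. When bounding $K_0$ or $K$ we normalize the three norms on the right to be $1$.

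Put
\[
N=\max(\inner{\lambda},N_2,N_3),\qquad Z=T+N+R_1+R_2+R_3 ,
\]
so that $Z^{-1}\leq\lambda\leq Z$. We write $A\la A'$ for $A\lesssim Z^{C\eps}A'$, with $C$ an absolute constant. A quantity is \emph{negligible} if it is $O(Z^{-10})$. Bernstein's inequality gives
\begin{equation}\label{eq Bern}
|\Lambda_t(h_1,h_2,h_3)|\lesssim\lambda^{3/2}\prod_j\norm{h_j}_{L^2},\qquad\text{hence}\qquad K_0\lesssim T\lambda^{3/2}.
\end{equation}

\subsection{Localization}
By stationary phase, the kernel of $\dot P_\lambda e^{\pm it|\nabla|}$ is, for every $k$,
\begin{equation}\label{eq wavekernel}
O_k\Big(\lambda^2\inner{\lambda t}^{-1/2}\big\langle\lambda(|x|-|t|)\big\rangle^{-k}\Big).
\end{equation}
An extra smooth homogeneous multiplier of degree $a$ adds a factor $\lambda^a$. Next, the explicit kernel of $e^{it\Delta}$ shows that the operator $e^{-it\Delta}V(t)e^{it\Delta}$ has kernel
\begin{equation}\label{eq kernel}
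(4\pi t)^{-2}e^{i(|y|^2-|x|^2)/4t}\,\widehat V\Big(t,\frac{y-x}{2t}\Big).
\end{equation}

\begin{lemma}\label{lem loc}
Either $K_0$ is negligible, or
\begin{equation}\label{eq loc1}
\max_jR_j\la\min_jR_j+TN+\lambda^{-1}
\end{equation}
and, if $T\geq2$,
\begin{equation}\label{eq loc2}
R_3\la R_2+\lambda T,\qquad\lambda T\la R_2+R_3 .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem loc}]
Let $|t|\leq4T$. By nonstationary phase, each of $V,u_2,u_3$ is smaller than any power of $Z^{-1}$, in $L^2\cap L^\infty$, at distance more than $CZ^\eps(TN+\lambda^{-1})$ from the support of the corresponding $1_{R_j}$. If \eqref{eq loc1} fails, two of these neighborhoods are disjoint.

Similarly, $F_j$ is concentrated within $Z^\eps$ of the support of $1_{R_j}$, and its tail contributes a negligible amount by Bernstein's inequality. For $t\sim T$ the kernel \eqref{eq kernel} is supported where $|x-y|\sim\lambda T$. This gives \eqref{eq loc2}.
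\end{proof}

\section{Local Smoothing along the Sound Cone}\label{sec Smooth}
Let $T\geq2$ and $T/2\leq t\leq4T$. For $j=2,3$ we have
\[
u_j(t,x)=\frac{e^{i|x|^2/4t}}{4\pi it}\,w_j\Big(t,\frac x{2t}\Big),\qquad w_j(t,z)=\int e^{-iz\cdot y}e^{i|y|^2/4t}F_j(y)\,dy .
\]
Therefore
\begin{equation}\label{eq zform}
\Lambda_t=\frac1{4\pi^2}\int V(t,2tz)\,w_2\overline{w_3}(t,z)\,dz .
\end{equation}
The sound cone has become the fixed circle $|z|=\frac12$. We estimate $w_j$ near this circle with Bessel functions and Plancherel's theorem in time. This is a classical way to prove smoothing estimates such as those of \cite{KY89,OR13}.

\begin{lemma}[Local Smoothing]\label{lem smooth}
Uniformly for $r=|z|\in[\frac14,1]$ and in the angular mode,
\[
\norm{w_j(\cdot,z)}_{L^\infty_t}\lesssim R_j^{1/2},\qquad
\norm{\partial_rw_j(\cdot,z)}_{L^2_t}\lesssim TR_j^{1/2},\qquad
\norm{w_j(\cdot,z)}_{L^2_t}\lesssim T^{4/5},
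\]
where the norms are taken over $[T/2,4T]$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem smooth}]
We drop the index $j$. For every real $p$ we have $\norm{\inner{y}^pF}_{L^2}\lesssim_pR^p$. Hence $\norm{w(t)}_{L^2}\lesssim1$ and $\norm{\nabla w(t)}_{L^2}\lesssim R$. Since $|w|$ is radial, the one-dimensional Sobolev inequality gives the first bound.

Next, uniformly in $k\in\mathbb Z$ and $a>0$,
\begin{equation}\label{eq Bessel}
|J_k(a)|\lesssim\inner{a}^{-1/3},\qquad|J_k'(a)|\lesssim a^{-1/2}.
\end{equation}
To see this, write $2\pi J_k(a)=\int_{-\pi}^\pi e^{i(a\sin\theta-k\theta)}d\theta$ and apply van der Corput's lemma where $|\sin\theta|\sim2^{-l}$. That set contributes $O(\min(2^{-l},2^{l/2}a^{-1/2}))$ to $J_k$ and $O(2^{-l/2}a^{-1/2})$ to $J_k'$. Summing in $l\geq0$ proves \eqref{eq Bessel}.

If $F=f(|y|)e^{ik\theta}$, then
\[
w(t,re^{i\theta})=2\pi(-i)^ke^{ik\theta}\int_0^\infty J_k(ra)e^{ia^2/4t}f(a)\,a\,da .
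\]
Apply Plancherel's theorem in the dual variables $a^2$ and $1/4t$, and note that $dt\sim T^2|d(1/t)|$. By \eqref{eq Bessel},
\[
\norm{\partial_rw}_{L^2_t}\lesssim T\big\||y|^{1/2}F\big\|_{L^2}\lesssim TR^{1/2},\qquad
\norm{w}_{L^2_t}\lesssim T\big\|\inner{y}^{-1/3}F\big\|_{L^2}\lesssim TR^{-1/3}.
\]
The first bound also gives $\norm{w}_{L^2_t}\lesssim(TR)^{1/2}$, and $\min(TR^{-1/3},(TR)^{1/2})\leq T^{4/5}$.
\end{proof}

\begin{proposition}\label{prop cone}
If $Z^\eps R_1\leq T/100$, then
\[
K_0\la\frac{\lambda^{1/2}R_1^2R_2^{1/2}}{T^2}+\min\bigg\{\Big(\frac{R_1R_2R_3}{\lambda T^2}\Big)^{1/2},\ \frac{\lambda R_1^2(R_2+R_3)^{1/2}}{T^{7/10}}\bigg\}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop cone}]
Let $\phi=\Delta^{-1}V$ and $E=\frac x{|x|}\cdot\nabla\phi$. Let $\vartheta(t,x)$ be a smooth radial cutoff, equal to $1$ where $\big||x|-t\big|\leq2Z^\eps R_1$ and supported where $\big||x|-t\big|\leq4Z^\eps R_1$. By \eqref{eq wavekernel}, $V$ and $E$ are smaller than any power of $Z^{-1}$ where $\vartheta\neq1$. Up to an error of that size in $L^\infty$,
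\[
V=\operatorname{div}\Big(\frac x{|x|}\vartheta E\Big)+\vartheta|x|^{-2}\Omega^2\phi .
\]
We insert this in \eqref{eq zform}. In the variable $z$, both terms are supported in a fixed annulus $\big||z|-\frac12\big|\leq4Z^\eps R_1/T$, on which Lemma~\ref{lem smooth} applies.

Since $\lambda R_1\geq1$, we have $\norm{\Omega^2G}_{L^2}\lesssim(\lambda R_1)^2$. Hence $\norm{(\Omega^2\phi)(t,2tz)}_{L^2_z}\lesssim\lambda^{1/2}R_1^2T^{-1}$. Placing $w_2$ in $L^\infty$ and $w_3$ in $L^2_z$, we bound the contribution of the second term by
\[
T\cdot T^{-2}\cdot\lambda^{1/2}R_1^2T^{-1}\cdot R_2^{1/2}.
\]

After an integration by parts in $z$, the first term contributes at most a constant times
\[
T^{-1}\iint|\vartheta E|(t,2tz)\big(|w_2||\partial_rw_3|+|w_3||\partial_rw_2|\big)\,dz\,dt .
\]
The two summands are symmetric, so consider the first. We have $\norm{E(t,2tz)}_{L^2_{t,z}}\lesssim(\lambda T)^{-1/2}$. With $w_2$ in $L^\infty$, this summand is
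\[
\la T^{-1}(\lambda T)^{-1/2}\cdot R_2^{1/2}\cdot(R_1/T)^{1/2}\,TR_3^{1/2}=\Big(\frac{R_1R_2R_3}{\lambda T^2}\Big)^{1/2}.
\]
Alternatively, \eqref{eq wavekernel} and $\norm{1_{R_1}h_1}_{L^1}\lesssim R_1$ give $\norm{E}_{L^\infty}\lesssim\lambda R_1T^{-1/2}$. With $w_2$ and $\partial_rw_3$ in $L^2_t$, the same summand is
\[
\la T^{-1}\cdot\lambda R_1T^{-1/2}\cdot(R_1/T)\cdot T^{4/5}\cdot TR_3^{1/2}=\lambda R_1^2R_3^{1/2}T^{-7/10}.\qedhere
\]
\end{proof}

\section{An Endpoint Trilinear Christ--Kiselev Lemma}\label{sec CK}
Free estimates transfer directly to profiles with more than half a time derivative. The functions dual to a retarded integral have slightly less. As in \cite{WY26}, we bridge this gap with the crude Bernstein bound, at the cost of a small power. We do so in Bourgain spaces, where the argument is standard; compare \cite{GTV97} and \cite[Section 2.6]{Tao06}.

\begin{lemma}\label{lem CK}
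\begin{enumerate}[(a)]
\item For every configuration, $K\la K_0+Z^{-10}$.
\item For every interval $J\subset I_T$ and $\mathcal N:\R\to L^2$,
\[
\norm{\chi_T(t)\int_{-\infty}^t1_J\,\mathcal N\,dt'}_{b,T}\lesssim\Big(\frac{|J|}T\Big)^\eps\sup_{\norm{h}_{b_0,T}\leq1}\Big|\int\chi_T\inner{\mathcal N,h}_{L^2}\,dt\Big| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem CK}]
(a) Split each $h_j(T\,\cdot)$ at time frequency $Z^{100}$. Since $H^{1/6}(\R)\subset L^3(\R)$, the high part has $L^3_tL^2_x$ norm $O(Z^{-25})$ and the low part has norm $O(1)$. By \eqref{eq Bern}, every term containing a high part is negligible. By Cauchy--Schwarz, the low part has the form
\begin{equation}\label{eq super}
\int e^{i\tau t}h_{j,\tau}\,d\tau,\qquad\int\norm{h_{j,\tau}}_{L^2}d\tau\lesssim Z^{200\eps}.
\end{equation}
Now apply the definition of $K_0$.

(b) Rescale to $T=1$. For $g$ supported in $J$ one has $\|\chi_T\int_{-\infty}^tg\|_{H^b}\lesssim\norm{g}_{H^{b-1}}$ by \cite[Lemma 2.1]{GTV97}. The dual of $H^{b-1}$ is $H^{1/2-\eps}$, so it remains to note that
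\[
\norm{1_Jh}_{H^{1/2-2\eps}}\lesssim|J|^\eps\norm{h}_{H^{1/2-\eps}} .
\]
This follows by interpolating the boundedness of $1_J$ on $H^{1/2-\eps}$ with $\norm{1_Jh}_{L^2}\lesssim|J|^{1/2-\eps}\norm{h}_{H^{1/2-\eps}}$.
\end{proof}

In one frequency regime we use the time regularity more directly.

\begin{lemma}\label{lem nonres}
If $\lambda\sim N\gg\min(N_2,N_3)$, then $K\la N^{-1/2}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem nonres}]
As above, we may assume that each $h_j$ has the form \eqref{eq super}. For interacting frequencies $\xi_2,\xi_3$ of $u_2,u_3$,
\[
\big||\xi_3|^2-|\xi_2|^2\pm|\xi_3-\xi_2|\big|\sim N^2 .
\]
Split each $h_j$ at $|\tau|=N^2/C$, with $C$ large. If all three parts are low, the rapid decay of $\widehat{\chi_T}$ gives the bound $\la T\lambda^{3/2}(TN^2)^{-10}$.

A high part has $L^2_{t,x}$ norm $\lesssim T^{1/2}(TN^2)^{-b_0}\la N^{-1}$. The other two factors are superpositions of free waves, and we claim that their product is $\la1$ in $L^2_{t,x}$ on $|t|\leq4T$, apart from the factor $\lambda^{1/2}$ in $V$. For $u_2\overline{u_3}$ this is the $L^4_{t,x}$ Strichartz estimate. For the acoustic wave times $u_j$, we put the former in $L^\infty_tL^2_x$ and use
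\[
\norm{u_j}_{L^2_tL^\infty_x}\lesssim T^\eps N^{2\eps}\norm{u_j}_{L_t^{2/(1-2\eps)}L_x^{1/\eps}}\la1 .
\]
Altogether $K\la\lambda^{1/2}N^{-1}$.
\end{proof}

\section{Trilinear Estimates for Free Waves}\label{sec Free}

\begin{proposition}\label{prop uniform}
For every configuration, $K_0\la1$. If $\inner{\lambda}\ll N_2\sim N_3$, then $K_0\la N^{-1/2}$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop uniform}]
On the Fourier side let $r=|\xi_2|$, $r'=|\xi_3|$, $\rho=|\xi_3-\xi_2|$, $p=r+r'$, and $q=r'-r$. Then $|q|<\rho<p$, and the triangle with sides $r,r',\rho$ has area
\[
\mathcal A=\tfrac14(p^2-\rho^2)^{1/2}(\rho^2-q^2)^{1/2}.
\]
At fixed $r,r'$, the angle $\varphi$ between $\xi_2$ and $\xi_3$ satisfies $|d\varphi|=\rho\,d\rho/2\mathcal A$. The radial functions $g=\rho^{1/2}|\widehat G|$ and $f_j=r^{1/2}|\widehat{F_j}|$ are bounded in $L^2(0,\infty)$. Taking absolute values after the time integration, it suffices to bound
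\[
\iiint\omega\,g(\rho)f_2(r)f_3(r')\,\big|\widehat{\chi_T}(pq\pm\rho+\tau)\big|\,d\rho\,dr\,dr',\qquad\omega=\frac{\rho(rr')^{1/2}}{\mathcal A}.
\]
Since $4rr'=p^2-q^2$, we have $\omega^2=\omega_1^2+\omega_2^2$, where
\[
\omega_1=\frac{2\rho}{(p^2-\rho^2)^{1/2}},\qquad\omega_2=\frac{2\rho}{(\rho^2-q^2)^{1/2}} .
\]
We treat these two kernels separately.

Let $L=Z^{20}$. At fixed $\rho$,
\[
\int_{\omega_1>L}\omega_1\,dp+\int_{\omega_2>L}\omega_2\,dq\lesssim\rho/L .
\]
By Schur's test in $(r,r')$ and $|\widehat{\chi_T}|\lesssim T$, these regions contribute $O(T\lambda^{3/2}/L)$, which is negligible. From now on we set $\omega_i=0$ where it exceeds $L$.

As $\norm{\widehat{\chi_T}}_{L^1}\lesssim1$, we may fix the argument of $\widehat{\chi_T}$. So let $\rho$ be determined by $pq\pm\rho=\tau'$, with $\tau'$ arbitrary. We must bound on $L^2$ the operator with kernel $\omega_ig(\rho)$ in the variables $(r,r')$. Since $dr\,dr'=dp\,d\rho/2p$, the square of its Hilbert--Schmidt norm is
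\[
\int g(\rho)^2\Big(\int\omega_i^2\,\frac{dp}{2p}\Big)d\rho .
\]
For $i=1$, put $y=p^2-\rho^2\geq4\rho^2L^{-2}$. The inner integral is at most
\[
\int_{4\rho^2L^{-2}}^\infty\frac{\rho^2\,dy}{y(y+\rho^2)}\lesssim\log Z .
\]
For $i=2$, the number $p_0=|pq|/\rho$ depends only on $\rho$, and $\omega_2^2=4p^2/y$ with $y=p^2-p_0^2$. The inner integral is $\int dy/y$ over a subset of $\lambda^2L^{-2}\lesssim y\lesssim N^2$, so it is again $O(\log Z)$. This proves $K_0\la1$.

Now let $\inner{\lambda}\ll N_2\sim N_3$. Then $\omega\lesssim\omega_2$ before truncation, so only $\omega_2$ matters. At fixed $r$, each of $\rho$, $\rho-q$, and $\rho+q$ has $r'$-derivative of size $\sim N$. Moreover
\[
\omega_2^2\lesssim\frac\lambda{\rho-q}+\frac\lambda{\rho+q},\qquad\lambda L^{-2}\lesssim\rho\pm q\lesssim\lambda
\]
on the support of $\omega_2g$. Hence
\[
\int\omega_2g\,dr'\leq\Big(\int g^2dr'\Big)^{1/2}\Big(\int_{\rho\sim\lambda}\omega_2^2\,dr'\Big)^{1/2}\lesssim N^{-1/2}\Big(\frac{\lambda\log Z}N\Big)^{1/2}\la N^{-1/2}.
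\]
The same holds with $r$ and $r'$ exchanged, and Schur's test finishes the proof.
\end{proof}

The next estimate assumes nothing about the location of the acoustic wave.

\begin{proposition}\label{prop near}
If $T\geq2$, then $K_0\lesssim T^{-1/4}\min(R_2,R_3)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop near}]
By conjugation we may assume $R_2\leq R_3$. Let $\mathcal M(x,y)$ be the integral of \eqref{eq kernel} against $\chi_T(t)e^{i\tau t}dt$. Since $\norm{F_2}_{L^1}\lesssim R_2$, it suffices to prove
\begin{equation}\label{eq column}
\sup_y\int|\mathcal M(x,y)|^2dx\lesssim T^{-1/2}.
\end{equation}
Write $x=y-\ell\nu$ with $\ell>0$ and $\nu\in\mathbb S^1$, and substitute $\rho=\ell/2t$. Then $t^{-2}|dt|=2\ell^{-1}d\rho$, and $(|y|^2-|x|^2)/4t=\rho\,y\cdot\nu-\ell\rho/2$. The acoustic phase $t\rho=\ell/2$ does not depend on $\rho$. Therefore
\[
|\mathcal M(x,y)|=\frac C\ell\Big|\int\chi\Big(\frac\ell{2\rho T}\Big)e^{-i\ell\psi(\rho)/2}g_\nu(\rho)\,d\rho\Big|,
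\]
where
\[
\psi(\rho)=\rho-\frac\tau\rho,\qquad g_\nu(\rho)=\rho^{1/2}e^{i\rho y\cdot\nu}\widehat G(\rho\nu).
\]
Expand the square and integrate against $\ell\,d\ell$. As $\ell\sim\lambda T$, two integrations by parts give
\[
\int|\mathcal M|^2\ell\,d\ell\lesssim\iint\big\langle\lambda T(\psi(\rho)-\psi(\rho'))\big\rangle^{-2}|g_\nu(\rho)||g_\nu(\rho')|\,d\rho\,d\rho' .
\]
If $\rho\sim\lambda$ and $|\psi(\rho)-a|\leq2^l/\lambda T$, then $|\rho^2-a\rho-\tau|\lesssim2^l/T$. This confines $\rho$ to a set of measure $O(2^{l/2}T^{-1/2})$, uniformly in $a$ and $\tau$. By Schur's test the double integral is $O(T^{-1/2}\norm{g_\nu}_{L^2}^2)$. Integrating in $\nu$ gives \eqref{eq column}.
\end{proof}

\section{Weighted Estimates}\label{sec Weight}

\begin{proposition}\label{prop weight}
There is $c>0$ such that, for every configuration,
\[
K\,\frac{m(N_3,R_3)}{m'(\lambda,R_1)\,m(N_2,R_2)}+K\,\frac{m'(\lambda,R_1)}{m(N_2,R_2)\,m(N_3,R_3)}\lesssim Z^{-2c}.
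\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop weight}]
Write the two ratios as $\Phi_uW_u$ and $\Phi_BW_B$, where
\begin{align*}
\Phi_u&=\Big(\frac{N_3}{\inner{\lambda}N_2}\Big)^s,&W_u&=\Big(\frac{R_3}{\lambda_-R_1R_2}\Big)^\sigma R_1^{-\sigma/8},\\
\Phi_B&=\Big(\frac{\inner{\lambda}}{N_2N_3}\Big)^s,&W_B&=\Big(\frac{\lambda_-R_1}{R_2R_3}\Big)^\sigma R_1^{\sigma/8}.
\end{align*}
We omit the subscript in statements that hold for both. Always $W\leq Z^{2\sigma}$.

We have $K=0$ unless the two largest of $\inner{\lambda},N_2,N_3$ are comparable, so we may assume $\Phi\lesssim1$. If all three are comparable, then $\Phi\sim N^{-s}$. Otherwise Lemma~\ref{lem nonres} or the second part of Proposition~\ref{prop uniform} applies. Using Lemma~\ref{lem CK}(a) here and below, we get
\begin{equation}\label{eq freq}
K\Phi\la N^{-s'}.
\end{equation}
We may also assume the conclusions \eqref{eq loc1} and \eqref{eq loc2} of Lemma~\ref{lem loc}. In each case below we gain a power of $Z$ that is independent of $\eps$. This suffices once $\eps$ is small.

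\medskip
\noindent{\bf Case 1: $\min R_j\geq TN+\lambda^{-1}$.} By \eqref{eq loc1}, $Z\la\min R_j$. Hence $W_u\la Z^{-\sigma/8}$ and $W_B\la Z^{-7\sigma/8}$, and we conclude by \eqref{eq freq}. In the remaining cases $Z\la TN+\lambda^{-1}$.

\medskip
\noindent{\bf Case 2: $\lambda\leq T^{-1}$ or $N\geq T^{0.001}$.} If $\lambda\leq T^{-1}$, then $Z\la N/\lambda$, and $K\la\lambda^{1/2}$ by \eqref{eq Bern}. Together with \eqref{eq freq} this gives $K\Phi\la Z^{-s'/2}$. Otherwise $Z\la TN\leq N^{1001}$, and $K\Phi\la Z^{-s'/1001}$. Both bounds beat $Z^{2\sigma}$.

\medskip
It remains to consider $\lambda>T^{-1}$ and $N<T^{0.001}$. Then $Z\la T^{1.001}$, so we may assume that $T$ is large, and it is enough to gain a power of $T$. Since $\sigma\leq10^{-5}$, any bound $K\la T^{-1/2000}$ is sufficient. By \eqref{eq freq}, so is any bound $W\la T^{-\sigma/400}$.

\medskip
\noindent{\bf Case 3: the second ratio.} If $\min(R_2,R_3)\leq T^{1/5}$, Proposition~\ref{prop near} gives $K\la T^{-1/20}$. Otherwise \eqref{eq loc2} gives $\lambda T^{6/5}\la R_2R_3$, and
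\[
W_B\la\big(T^{1.001}\big)^{9\sigma/8}\,T^{-6\sigma/5}\leq T^{-\sigma/20}.
\]

\medskip
\noindent{\bf Case 4: the first ratio.} If $R_1\leq T^{1/20}$, the second bound in Proposition~\ref{prop cone} gives
\[
K\la NR_1^2Z^{1/2}T^{-7/10}\la T^{-1/20}.
\]
So let $R_1>T^{1/20}$. If $R_2\geq\lambda T$, then $R_3\la R_2$ by \eqref{eq loc2}, and $W_u\la R_1^{-\sigma/8}\leq T^{-\sigma/160}$. If $R_2<\lambda T$, then $R_3\la\lambda T$, and
\[
W_u\la\Big(\frac{NT}{R_1R_2}\Big)^\sigma T^{-\sigma/160}.
\]
When $R_1R_2\geq T^{1-1/400}$ this is at most $T^{-\sigma/400}$, because $\frac1{1000}+\frac1{400}-\frac1{160}<-\frac1{400}$. When $R_1R_2<T^{1-1/400}$, Proposition~\ref{prop cone} applies again. Its first bound, with $R_3\la\lambda T$, gives
\[
K\la\Big(\frac{NR_1R_2}T\Big)^{1/2}\leq T^{-3/4000}.
\]
All cases are now covered.
\end{proof}

For an interval $J\subset I_T$, put $\gamma(J)=T^{-c}(|J|/T)^\eps$ and
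\begin{align*}
\mathcal D_J(G,F)&=-i\chi_T(t)\int_{-\infty}^t1_J\,e^{-it'\Delta}\Big(e^{it'\Delta}F\cdot|\nabla|^{1/2}\operatorname{Re}e^{-it'|\nabla|}G\Big)dt',\\
\mathcal E_J(F,F')&=-i\chi_T(t)\int_{-\infty}^t1_J\,e^{it'|\nabla|}|\nabla|^{1/2}\Big(e^{it'\Delta}F\cdot\overline{e^{it'\Delta}F'}\Big)dt' .
\end{align*}
The profiles are evaluated at time $t'$. Products are understood as the sums of their dyadic pieces, and the next proof shows that these sums converge.

\begin{corollary}\label{cor Duhamel}
We have
\[
\norm{\mathcal D_J(G,F)}_{X^1_T}\lesssim\gamma(J)\norm{G}_{Y_T}\norm{F}_{X_T},\qquad
\norm{\mathcal E_J(F,F')}_{Y^1_T}\lesssim\gamma(J)\norm{F}_{X_T}\norm{F'}_{X_T}.
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor Duhamel}]
Write $F=\sum_{N,R}\widetilde P_N1_R(1_RP_NF)$ with fattened projections $\widetilde P_N$, and decompose $F'$ and $G$ likewise. Apply Lemma~\ref{lem CK}(b) to each dyadic piece of the output. The resulting pairings have the form $\int\chi_T\Lambda_t\,dt$. The test function is $h_3$ for $\mathcal D_J$, and it is $\overline{h_1}$ for $\mathcal E_J$.

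Now expand each $h_j$ in angular modes $k_j$. By rotation invariance, only the terms with $k_3=k_1+k_2$ survive. Since $\mu>\frac12$, the sequence space with norm $\norm{\inner{k}^\mu a_k}_{\ell^2}$ is an algebra under convolution. Thus the bound with constant $O(K)$ holds for general $h_j$, provided that the two inputs carry $\inner{\Omega}^\mu$ and the test function carries $\inner{\Omega}^{-\mu}$.

By Proposition~\ref{prop weight}, it remains to sum $Z^{-2c}$ over all configurations with the given $T$. Only $O(l^6)$ of them have $Z\sim2^l$, and $Z\geq T$. The sum is therefore $O(T^{-c})$.
\end{proof}

\section{Global Existence and Scattering}\label{sec Scat}
On $J=[t_0,t_1]\subset I_T$, the system \eqref{eq ZB} is the restriction to $J$ of
\begin{equation}\label{eq fixed}
F=\chi_TF(t_0)+\mathcal D_J(G,F),\qquad G=\chi_TG(t_0)+\mathcal E_J(F,F).
\end{equation}
We consider solutions whose profiles agree, locally in time, with elements of $X_T\times Y_T$. Since $\gamma(J)\to0$ as $|J|\to0$, Corollary~\ref{cor Duhamel} gives uniqueness in this class.

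\begin{proof}[Proof of Theorem~\ref{thm main}]
By the symmetry $(u,B)(t)\mapsto(\bar u,\bar B)(-t)$, it suffices to treat $t\geq0$. By \eqref{eq embed}, $\norm{u_0}_X\lesssim\delta$ and $\norm{B_0}_Y\leq M'$ for some $M'\lesssim M$.

Let $\gamma_0$ be a small multiple of $(M'+1)^{-1}$. Divide $[0,\infty)$ into consecutive intervals $J_k=[t_k,t_{k+1}]$, each contained in some $I_T$, with $\gamma(J_k)\leq\gamma_0$. Only finitely many $I_T$ need to be subdivided, so
\[
\Gamma=\sum_k\gamma(J_k)<\infty ,
\]
and $\Gamma$ depends only on $M$ and the fixed parameters.

Suppose that the solution has been constructed up to $t_k$, and that
\begin{equation}\label{eq boot}
\norm{F(t_k)}_X\leq1,\qquad\norm{G(t_k)}_Y\leq M'+1 .
\end{equation}
By Corollary~\ref{cor Duhamel}, the right side of \eqref{eq fixed} for $J=J_k$ is a contraction on a ball of radius $O(M'+1)$ in $X_T\times Y_T$. The first equation is linear in $F$, so the fixed point satisfies $\norm{F}_{X_T}\lesssim\norm{F(t_k)}_X$. Since $b>\frac12$, we obtain for $t\in J_k$
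\begin{equation}\label{eq incr}
\begin{aligned}
\norm{F(t)-F(t_k)}_{X^1}&\leq C\gamma(J_k)(M'+1)\norm{F(t_k)}_X,\\
\norm{G(t)-G(t_k)}_{Y^1}&\leq C\gamma(J_k)\norm{F(t_k)}_X^2 .
\end{aligned}
\end{equation}
Both differences are continuous in $t$ with values in $H^s$.

Let $A=e^{C(M'+1)\Gamma}$. As long as \eqref{eq boot} has held at the previous steps, \eqref{eq incr} yields
\[
\norm{F(t_{k+1})}_X\leq A\norm{u_0}_X,\qquad\norm{G(t_{k+1})}_Y\leq M'+C\Gamma A^2\norm{u_0}_X^2 .
\]
For $\delta$ small in terms of $M$, this gives \eqref{eq boot} at $t_{k+1}$. The solution is therefore global.

Finally, $X^1,Y^1\subset H^s$, and the sum of $\gamma(J_k)$ over the intervals that meet $[t,\infty)$ is $O_M(\inner{t}^{-c})$. By \eqref{eq incr}, $F(t)$ and $G(t)$ converge in $H^s$ at this rate. Their limits are $u_+$ and $B_+$.
\end{proof}

\section{Failure of Scattering in the Energy Space}\label{sec Fail}
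We construct small data whose energy is negative in a frame moving at the speed of sound.

\begin{proof}[Proof of Theorem~\ref{thm fail}]
Let $v$ be the gradient field with $\partial_tn=-\operatorname{div}v$, so that $\partial_tv=-\nabla(n+|u|^2)$. Smooth finite energy data with $\norm{u_0}_{L^2}$ small have global smooth solutions \cite{AA84,GM94}. These conserve $\norm{u}_{L^2}$, as well as
\[
H=\int|\nabla u|^2+n|u|^2+\tfrac12(n^2+|v|^2)\,dx,\qquad P=\int\operatorname{Im}(\bar u\nabla u)+nv\,dx .
\]
Since $H\geq\norm{\nabla u}_{L^2}^2+\frac14\norm{n}_{L^2}^2-\norm{u}_{L^4}^4$, the Gagliardo--Nirenberg inequality shows that $\norm{u}_{H^1}$ and $\norm{n}_{L^2}$ stay bounded. Consider the conserved quantity
\[
\mathcal L=H-P_1+\tfrac14\norm{u}_{L^2}^2=\int\big|(\nabla-\tfrac i2e_1)u\big|^2+\tfrac12(n-v_1)^2+\tfrac12v_2^2+n|u|^2\,dx .
\]
If $\mathcal L<0$, then $\norm{n}_{L^2}\norm{u}_{L^4}^2\geq-\mathcal L$ at all times, so $\inf_t\norm{u(t)}_{L^4}>0$. This excludes scattering in $L^2$. Indeed, the asymptotic state would lie in $H^1$, and interpolation with the $H^1$ bound would give $\norm{u(t)}_{L^4}\to0$.

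Fix a real Schwartz function $\varphi\neq0$. Choose a real $\vartheta$ with $\hat\vartheta\in C_c^\infty(\{\xi_1\neq0\})$ and $\int\varphi^2\partial_1\vartheta<0$. After multiplying first $\vartheta$, and then $\varphi$, by a large constant, we have
\begin{equation}\label{eq neg}
\int|\nabla\varphi|^2+\varphi^2\partial_1\vartheta+\tfrac12(\partial_2\vartheta)^2\,dx<0 .
\end{equation}
For $0<h<1$ set
\[
u_0=h^3e^{ix_1/2}\varphi(h^2x_1,h^3x_2),\qquad\Theta=h^2\vartheta(h^2x_1,h^3x_2),\qquad n_0=\partial_1\Theta,\qquad v_0=\nabla\Theta .
\]
A change of variables and \eqref{eq neg} give
\[
\mathcal L=h^5\int(\partial_1\varphi)^2+h^2(\partial_2\varphi)^2+\varphi^2\partial_1\vartheta+\tfrac12(\partial_2\vartheta)^2\,dx<0 .
\]

Here $B_0=|\nabla|^{-1/2}\partial_1\Theta+i|\nabla|^{1/2}\Theta$. Since $\hat\vartheta$ vanishes near $\xi_1=0$, both $\inner{\nabla}^sB_0$ and $e^{-ix_1/2}\inner{\nabla}^su_0$ have the form $h^3f_h(h^2x_1,h^3x_2)$, with $f_h$ bounded in the Schwartz class. So $\inner{\nabla}^su_0$ and $\inner{\nabla}^sB_0$ are $O(h^{1/2})$ in $L^2$, and each application of $\inner{x}$ or $\Omega$ costs at most $O(h^{-3})$. By interpolation,
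\[
\norm{u_0}_{\HH^{s,\alpha,\mu}}+\norm{B_0}_{\HH^{s,\alpha,\mu}}\lesssim h^{\frac12-3(\alpha+\mu)},
\]
which tends to zero with $h$ when $\alpha+\mu<\frac16$.
\end{proof}

\end{document}
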